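\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\longrightarrow}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\HOM}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nuc}{Nuc}
\DeclareMathOperator{\Perf}{Perf}
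\DeclareMathOperator{\thick}{thick}

\begin{document}

\title[Grothendieck existence for categories]{The Grothendieck Existence
Theorem for Categories via Bousfield's Techniques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A proper formal scheme with an ample line bundle is algebraic. Without
the line bundle it still has an analytic generic fibre, obtained by
gluing affine pieces. A formal deformation of a smooth and proper dg
category has no affine pieces, and because of curvature it is not even
clear that any of its objects survive on a generic fibre.

We prove that every such deformation comes from a unique smooth and
proper category over complexes of Banach modules. The main step is a
finite resolution of the diagonal, by external products of infinite
objects constructed by attaching cells. A generic fibre with the correct
Hochschild cohomology, and a criterion for algebraization, follow.
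\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $A$ be a noetherian ring, complete with respect to an ideal $I$, and
put $A_n=A/I^{n+1}$. Assume that $A_0$ has finite Krull dimension; the
main examples are $k[[t]]$ and $\mathbb Z_p$. Suppose that for each $n$ we
have a smooth and proper $A_n$--linear category $\C_n$, together with
equivalences
$$
\C_{n+1}\otimes_{A_{n+1}}A_n\simeq\C_n.
$$
The existence problem asks for a single smooth and proper category from
which all the $\C_n$ are obtained by reduction.

One might first look for a smooth and proper dg algebra over $A$. Binda
and Porta~\cite{BP} proved that reduction is fully faithful on the
categories defined by such algebras, and asked for a description of its
image. One cannot hope for the image to be everything: non--algebraic
formal deformations of projective varieties are the usual obstacle,
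see~\cite{AT}.

For formal schemes the remedy is to pass to analytic geometry. Its
categorical form is the theory of nuclear modules of Clausen and
Scholze~\cite{S} and of Efimov~\cite{E}. Montagnani~\cite{Mo} has compared
the smoothness of a rigid variety with the smoothness of its category of
nuclear modules, and has studied the compact generation of that category.
But a formal scheme comes with affine open sets, and a deformation of a
category does not.

There is a more basic difficulty, the {\em curvature problem}
of~\cite{KL}. An object of $\C_0$ is in general obstructed, and does not
lift to the $\C_n$. Over $k[[t]]$, Lowen and Van den Bergh~\cite{LV} and
Blanc, Katzarkov and Pandit~\cite{BKP} found a compact generator which does
lift, by coning off the obstruction class. Nothing prevents this
generator from being $t$--torsion. Their theorems therefore leave open the
possibility that every object dies when $t$ is inverted.

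We solve the existence problem by enlarging the class of compact objects
slightly.
\medskip

\noindent{\bf Definition~\ref{bounded objects}.} {\em An object of $\C_n$
is {\em bounded} if it lies in the thick subcategory generated by a
coproduct of copies of a compact generator. The category $\C^b$ consists of
the compatible systems $(x_n)$ of bounded objects.}
\medskip

When $\C_n=D(A_n)$ we write $\B$ for $\C^b$. It is the category of bounded
complexes of {\em Banach modules}, that is of direct summands of completed
free $A$--modules, with the completed tensor product. A $\B$--linear
category is called smooth and proper if it is dualizable, and its
evaluation and coevaluation have $\B$--linear right adjoints. In the
setting above, our main theorem reads as follows.
\medskip

\noindent{\bf Theorem~\ref{existence}.} {\em The $\B$--linear category
$\C^b$ is smooth and proper. Its reductions are the categories of bounded
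objects in the $\C_n$, they determine the $\C_n$, and $\C^b$ is the only
dualizable $\B$--linear category with these reductions. The construction
commutes with duals, tensor products and base change, and every linear
functor $\C^b\to\D^b$ has a unique kernel.}
\medskip

It follows that every formal deformation is the reduction of a smooth and
proper category over nuclear $A$--modules (Corollary~\ref{nuclear}). Over a
discrete valuation ring with fraction field $K$, we get a generic fibre
$\C_K$. It is smooth and proper over complexes of Banach spaces, and its
Hochschild cohomology is the one predicted by the formal family
(Theorem~\ref{generic fibre}). In particular, if $\C_0\neq0$ and
$\HH^{-1}(\C_0)=0$, then no curvature can kill it. We also characterize the
algebraizable families (Theorem~\ref{algebraization}), which answers the
question of Binda and Porta over the base $\operatorname{Spec}A$. For
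$A=k[[t]]$, they are those whose generic fibre is generated by a perfect
object.

All of this rests on one statement. Let $\Delta$ be the diagonal of the
family, that is the system of kernels of the identity functors.
\medskip

\noindent{\bf Theorem~\ref{diagonal}.} {\em There are bounded objects $P$
of the family and $Q$ of the dual family, such that $\Delta$ is a direct
summand of a finite extension of shifts of coproducts of copies of
$Q\boxtimes P$. The length of the extension depends only on $\C_0$.}
\medskip

Smoothness resolves the diagonal of each $\C_n$ separately. But these
resolutions need not be compatible, and their lengths may grow with $n$.
The way around this is in the spirit of Neeman~\cite{N}, who obtained
Grothendieck duality by admitting infinite coproducts and using the methods
of Bousfield~\cite{B}. We attach infinitely many cells to a compact
generator of $\C_0$, until no positive self--extensions are left. The
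resulting object $P_0$ is not compact. However it is bounded, and it lifts
to every deformation. The essential observation is that the same vanishing
holds one level up, in the category of modules in $\C_0$ over the
endomorphism algebra of $P_0$. There it allows us to lift the resolution
of the diagonal as well.

Several ingredients are not new. The cell attachment of
Section~\ref{S2} is the construction of compactly generated weight
structures, due to Pauksztello~\cite{P}. Levy and Sosnilo~\cite{LS} use these
weight structures to compare categories with connective rings, for the
purposes of $K$--theory. Replacing a large generator by a coproduct of
copies of itself is Bazzoni's device of good tilting modules~\cite{Ba}.
Generation by unobstructed objects appears as a hypothesis in Lurie's study
of artinian deformations~\cite[\S5.3]{L1}, and Lemma~\ref{lifting} is a form
of standard obstruction theory, compare~\cite{Lo}. We include the proofs of
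what we need.

Section~\ref{S1} contains the preliminaries, and Section~\ref{S2} constructs
$P_0$. The diagonal is resolved in Section~\ref{S3}, and the existence
theorem is deduced in Section~\ref{S4}. Sections~\ref{S5} and~\ref{S6} give
the applications. Much of the argument needs only smoothness and
boundedness of the special fibre, so it applies also to open varieties and
to $D$--modules.

Three limitations should be pointed out. Uniqueness is proved over $\B$, and
we make no claim of uniqueness over nuclear modules. We do not know whether
the generic fibre of a non--zero smooth and proper family can vanish when
$\HH^{-1}(\C_0)\ne0$. Finally the $\mathbb Z$--grading is indispensable:
Example~\ref{counterexample} shows that the $2$--periodic version of
Theorem~\ref{diagonal} is false.

\section{Preliminaries on formal families}
\label{S1}

The ring $A$ and the ideal $I$ are always as in the Introduction. Since we
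take limits and tensor products of categories, our categories are stable
$\infty$--categories as in~\cite{L2}. The symbols $\Hom$ and $\Ext$ refer to
their triangulated homotopy categories. Complexes are graded
cohomologically, and tensor products are derived unless we say otherwise.
We write $x^{(J)}$ for a coproduct of copies of $x$ indexed by a set $J$, and
$\thick(x)$ for the smallest thick subcategory containing $x$.

If $R$ is a dg algebra over a commutative ring, $D(R)$ is its derived
category of right modules and $R^e=R^{op}\otimes R$. The algebra is {\em
smooth} if $R\in\thick(R^e)$ in $D(R^e)$. It is {\em proper} if it is a
perfect complex over the ground ring.

\begin{defin}
A {\em formal family} $\C_\bullet$ is a sequence of presentable stable
$A_n$--linear categories $\C_n$, with linear equivalences
$\C_{n+1}\otimes_{A_{n+1}}A_n\simeq\C_n$. A morphism of families is a
compatible sequence of linear, colimit preserving functors. We put
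$\C=\lim\C_n$. The reduction of an object $x$ to $\C_n$ is denoted $x_n$.
\end{defin}

Formal families are tensored termwise. The unit is the family $D(A_n)$, whose
limit we call $\T$. We write $\C\hot\D$ for the limit of
$\C_\bullet\otimes\D_\bullet$. Taking the limit is a lax symmetric monoidal
functor. Thus $\T$ acts on $\C$, and there is a $\T$--bilinear external
product $\boxtimes:\C\times\D\to\C\hot\D$. Colimits in $\C$ are computed
termwise.

\begin{lemma}
\label{nakayama}
Let $\C_\bullet$ be a formal family.
\begin{itemize}
\item[(1)] Let $x\in\C_n$. If $x_0$ is zero, or is compact, then so is $x$.
\item[(2)] Let $x,y\in\C$. Suppose $\Ext^i(x_0,y_0\otimes_{A_0}M)=0$ for all
$i>0$ and all $A_0$--modules $M$. Then $\Ext^i(x,y)=0$ for $i>0$, and
$\Hom(x,y)\to\Hom(x_0,y_0)$ is surjective.
\end{itemize}
\end{lemma}

\begin{proof}
The category $\C_0$ is the category of $A_0$--modules in $\C_n$. The
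$I$--adic filtration of $A_n$ gives every $y\in\C_n$ a functorial finite
filtration, whose graded pieces are the restrictions of the objects
$y_0\otimes_{A_0}I^j/I^{j+1}$. By adjunction $\RHom(x,y)$ has a functorial
finite filtration with graded pieces
$$
\RHom\bigl(x_0,\;y_0\otimes_{A_0}I^j/I^{j+1}\bigr),\qquad 0\le j\le n.
$$
This proves (1). In (2), the piece with $j=n$ is the fibre of the map
$\RHom(x_n,y_n)\to\RHom(x_{n-1},y_{n-1})$. Hence these complexes have no
positive cohomology, and the transition maps are surjective on $H^0$. Their
homotopy limit is $\RHom(x,y)$, and the Milnor sequence completes the proof.
\end{proof}

We call a complex over a commutative ring {\em bounded} if it is
quasi--isomorphic to a bounded complex of projective modules. Over a field
this is the usual notion. In general $V$ is bounded if and only if its
cohomology is bounded above, and there is an integer $b$ with
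$\Ext^i(V,M)=0$ for all $i>b$ and all modules $M$.

\begin{defin}
A formal family $\C_\bullet$ is {\em admissible} if each $\C_n$ has a single
compact generator, and $\C_0=D(R_0)$ where $R_0$ is smooth and bounded over
$A_0$. It is {\em smooth and proper} if in addition $R_0$ is proper.
\end{defin}

These conditions do not depend on the choice of $R_0$. Note that the
generators for different $n$ are not assumed to be compatible.

\begin{example}
\label{examples}
Let $A=k[[t]]$ and $I=(t)$, and let $\C_0=D(R_0)$ with $R_0$ smooth and
bounded over the field $k$. For instance, $\C_0$ could be the derived
category of quasi--coherent sheaves on a smooth separated variety~\cite{BV},
or of $D$--modules on it in characteristic zero.

By \cite[Theorems 1.1 and 1.2]{BKP}, the compactly generated formal
deformations of $\C_0$ are exactly the $k[[t]]$--points of the formal moduli
problem attached to its Hochschild complex. Moreover each has a compatible
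system of compact generators. So all of these points, curved or not, define
admissible families.
\end{example}

\begin{defin}
\label{bounded objects}
Let $\C_\bullet$ be admissible, and let $G$ be a compact generator of
$\C_n$. An object of $\C_n$ is {\em bounded} if it lies in $\thick(G^{(J)})$
for some set $J$. These objects form a thick subcategory $\C_n^b$, independent
of $G$. We put $\C^b=\lim\C_n^b\subset\C$. For the unit family we use the
notation $\B_n=D(A_n)^b$ and $\B=\T^b$.
\end{defin}

To keep these categories small, fix an uncountable strong limit cardinal
exceeding the cardinalities of the rings and algebras under discussion. In
the definitions of boundedness allow only index sets and modules below it.
Our constructions respect this bound, and we will not mention it again.

\begin{lemma}
\label{detecting}
Let $\C_\bullet$ be admissible, let $G$ be a compact generator of $\C_n$, and
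put $R=\REnd(G)$. Then $R$ is smooth and bounded over $A_n$, and it is proper
if the family is. For $x\in\C_n$ the following are equivalent: $x$ is
bounded; the complex $\RHom(G,x)$ is bounded; $x_0$ is bounded.
\end{lemma}

\begin{proof}
A complex $V\in D(A_n)$ is bounded as soon as $V_0$ is. Indeed, the $I$--adic
filtration of $V$ shows that it is bounded above. The $I$--adic filtration of
a module $M$ shows that $\Ext^i(V,M)$ vanishes in the same range as for $V_0$.

The object $G_0$ is a compact generator of $\C_0$, and
$\RHom(G,x)_0=\RHom(G_0,x_0)$ because $G$ is compact. Hence $R$ is bounded.
Lemma~\ref{nakayama}(1), applied to $R\in D(R^e)$ and to $R\in D(A_n)$, gives
the assertions on smoothness and properness.

Since $R$ is bounded, $\RHom(G,x)$ is bounded for every bounded $x$. Since $R$
is smooth, $x=x\otimes_RR$ lies in $\thick(\RHom(G,x)\otimes_{A_n}G)$, which
gives the converse. The first paragraph now gives the equivalence with the
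boundedness of $x_0$.
\end{proof}

\begin{lemma}
\label{homs}
Let $\C_\bullet$ be admissible and let $x,y\in\C_n^b$. Then $\RHom(x,y)$ is a
bounded complex, and for $m\le n$ the natural map
$$
\RHom(x,y)\otimes_{A_n}A_m\la\RHom(x_m,y_m)
$$
is an isomorphism.
\end{lemma}

\begin{proof}
We may assume $x=G^{(J)}$. Represent $\RHom(G,y)$ by a bounded complex $V$ of
projectives. Then $\RHom(x,y)$ is the product $V^J$. Its terms are flat, since
$A_n$ is noetherian. Over a noetherian ring of finite Krull dimension, flat
modules have finite projective dimension \cite[II, 3.2.7]{RG}. So $V^J$ is
bounded. Finally, the ordinary tensor product with the finitely presented
module $A_m$ commutes with products.
\end{proof}

For $x,y\in\C^b$ the complexes $\RHom(x_n,y_n)$ therefore define an object
$\HOM(x,y)$ of $\B$.

\begin{remark}
\label{duals}
Admissible families are closed under tensor products and base change, and an
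external product of bounded objects is bounded. In particular $\B$ is symmetric
monoidal, and acts on $\C^b$.

An admissible family has a dual $\C_\bullet^\vee$, which is again admissible:
if $\C_n=D(R)$ then $\C_n^\vee=D(R^{op})$. The evaluation is
$\langle x,y\rangle=x\otimes_Ry$, and it takes pairs of bounded objects to
bounded complexes. The coevaluation is an object
$$
\Delta\in\C^\vee\hot\C,
$$
with $\Delta_n$ the diagonal bimodule $R$. We put
$\HH^*(\C)=\Ext^*(\Delta,\Delta)$.
\end{remark}

\section{Silting objects, by attaching cells}
\label{S2}

Let $E$ be a dg algebra over $A_0$. An object $w\in D(E)$ is {\em connective}
if $H^i(w)=0$ for $i>0$. If $w$ is connective, so is $w\otimes_{A_0}M$ for every
$A_0$--module $M$. We do not assume that $E$ itself is connective.

\begin{defin}
In this article an object $F\in D(E)$ is called {\em silting} if
\begin{itemize}
\item[(1)] $F$ is connective;
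\item[(2)] $\Ext^i(F,w)=0$ for $i>0$ and $w$ connective;
\item[(3)] every connective $w$ receives a map $F^{(J)}\to w$ which is
surjective on $H^0$.
\end{itemize}
\end{defin}

\begin{lemma}
\label{cells}
The category $D(E)$ has a silting object $F$. It can be chosen to be the
homotopy colimit of a sequence $E=F^0\to F^1\to\cdots$, in which the cone of
each map is a coproduct of objects $\Sigma^{-j}E$ with $j\ge0$.
\end{lemma}

\begin{proof}
Given $F^r$, define $F^{r+1}$ by the triangle
$$
\coprod_{j\ge1}\ \coprod_{H^j(F^r)}\Sigma^{-j}E\la F^r\la F^{r+1}\la,
$$
in which the first map is the tautological one. The cones have the stated
form. Cohomology commutes with the homotopy colimit \cite[Lemma 2.8]{N}, and
every class of positive degree dies at the next stage. So $F$ is connective.

Let $w$ be connective. For $i>0$ and $j\ge0$ we have
$\Ext^i(\Sigma^{-j}E,w)=H^{i+j}(w)=0$. By induction $\Ext^i(F^r,w)=0$ for
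$i>0$, and each map $\Hom(F^{r+1},w)\to\Hom(F^r,w)$ is surjective. The Milnor
sequence gives (2). It also shows that $\Hom(F,w)\to\Hom(E,w)=H^0(w)$ is
surjective, and this implies (3).
\end{proof}

The next lemma will be used three times. It produces finite resolutions in
the limit category from information on the special fibre alone.

\begin{lemma}
\label{resolving}
Let $\M_\bullet$ be a formal family with $\M_0=D(E)$. Let $F,y\in\M$, with $F_0$
silting and $y_0$ connective. Suppose there is an $\ell\ge0$ such that
$$
\Ext^i(y_0,w)=0\quad\text{for all $i>\ell$ and all connective $w$.}
$$
Then $y$ is a direct summand of an iterated extension of $\ell+1$ objects
$\Sigma^jF^{(J_j)}$, $0\le j\le\ell$. In particular $y\in\thick(F^{(J)})$ for
some $J$.
\end{lemma}

\begin{proof}
Put $y^0=y$, and suppose we have defined $y^j\in\M$ with connective reduction.
By Lemma~\ref{nakayama}(2) every map $F_0\to y^j_0$ lifts to $\M$. Hence there
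is a triangle
$$
y^{j+1}\la F^{(J_j)}\la y^j\la\Sigma y^{j+1},
$$
where the reduction of the middle map is surjective on $H^0$. The long exact
sequence shows that $y^{j+1}_0$ is connective, and we may continue.

Consider the composite $y\to\Sigma y^1\to\cdots\to\Sigma^{\ell+1}y^{\ell+1}$.
Its fibre is an extension of the required form. By Lemma~\ref{nakayama}(2),
applied to $y$ and $\Sigma^\ell y^{\ell+1}$, the composite vanishes. So $y$ is a
summand of the fibre.
\end{proof}

\begin{example}
\label{banach}
Take the unit family and $F=A$. Lemma~\ref{resolving} applies to a suspension
of any object of $\B$. Thus $\B$ is the thick subcategory generated by the
coproducts $A^{(J)}\in\T$. The complex $\RHom(A^{(J)},A^{(J')})$ is concentrated
in degree $0$, where it consists of the $A$--linear maps between the completed
free modules. It follows that termwise reduction identifies the bounded homotopy
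category of Banach modules with the homotopy category of $\B$.
\end{example}

\begin{prop}
\label{good}
Let $R$ be a smooth and bounded dg algebra over $A_0$. There is a bounded
silting object $P_0\in D(R)$ with $R\in\thick(P_0)$.
\end{prop}

\begin{proof}
Let $F$ be as in Lemma~\ref{cells}. Choose $b$ so that $\Ext^i_{A_0}(R,M)=0$
for $i>b$ and all modules $M$. The same vanishing holds for $\Sigma^{-j}R$ when
$j\ge0$, and hence for every $F^r$. By the Milnor sequence
$\Ext^i_{A_0}(F,M)=0$ for $i>b+1$. Being also connective, $F$ is bounded as a
complex. By Lemma~\ref{detecting} it is a bounded object of $D(R)$.

Choose $a\ge0$ so that $\Sigma^aR$ is connective. For connective $w$ and $i>a$
we have $\Ext^i(\Sigma^aR,w)=H^{i-a}(w)=0$. Lemma~\ref{resolving}, for the ring
$A_0$ and the zero ideal, shows that $R\in\thick(F^{(J)})$ for some non--empty
$J$. Take $P_0=F^{(J)}$.
\end{proof}

\section{Resolving the diagonal}
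\label{S3}

Throughout this section $\C_\bullet$ is an admissible family.

\begin{lemma}
\label{lifting}
Put $N=I^{n+1}/I^{n+2}$. If $x\in\C_n^b$ satisfies
$\Ext^2(x_0,x_0\otimes_{A_0}N)=0$, then $x$ is the reduction of an object of
$\C_{n+1}^b$.
\end{lemma}

\begin{proof}
In this proof $\otimes$ is the ordinary tensor product, and $\otimes^L$ the
derived one. Write $\C_{n+1}=D(R')$, with $R'$ a semifree dg algebra over
$A_{n+1}$. Then $\C_n=D(R)$ with $R=R'/NR'$. Represent $x$ by a semifree
$R$--module. As a complex of $A_n$--modules it is K--flat.

Let $x'$ be the free graded $R'$--module on the same basis. Lift the values of
the differential on the basis, and extend by the Leibniz rule to a map $d'$.
Since $N^2=0$, the square of $d'$ induces a closed $R$--linear map
$x\to x\otimes_{A_n}N$ of degree $2$. Its class lies in
$\Ext^2_R(x,x\otimes_{A_n}N)$, which by adjunction is the group assumed to
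vanish. Write this map as $dh+hd$, and replace $d'$ by $d'-h$. Then $x'$ is a dg
module, and $x'\otimes A_n=x$.

As $x'$ may be unbounded, we must check that this ordinary reduction is the
derived one. Choose $b$ with $H^i(x)=0$ for $i>b$. If $M$ is an $A_n$--module,
then $x'\otimes M=x\otimes^L_{A_n}M$ has no cohomology above degree $b$. The
terms of $x'$ are flat over $A_{n+1}$, so the same holds for every
$A_{n+1}$--module $M$. Let $C^m$ be the cokernel of $x'^{\,m-1}\to x'^{\,m}$. For
$m\ge b+2$ we obtain
$$
\Tor_1(C^m,M)=H^{m-1}(x'\otimes M)=0.
$$
Thus $C^m$, which is the module of cycles in degree $m+1$, is flat. The
truncation $\tau^{\le b+3}x'$ is therefore a bounded above complex of flat
modules. The quotient of $x'$ by it is exact with flat cycles, and remains exact
after tensoring with any module. Hence $x'\otimes^LA_n=x$. The lift is bounded by
Lemma~\ref{detecting}.
\end{proof}

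\begin{theorem}
\label{diagonal}
There exist an algebra $\Lambda$ in $\B$, a left $\Lambda$--module $P$ in $\C^b$
and a right $\Lambda$--module $Q$ in $(\C^\vee)^b$, with the following properties.
\begin{itemize}
\item[(1)] $Q\boxtimes_\Lambda P\simeq\Delta$.
\item[(2)] In the category of left $\Lambda$--modules in $\C$, the object $P$ is a
summand of an iterated extension of free modules
$\Sigma^j\Lambda\otimes P^{(J_j)}$, $0\le j\le\ell$.
\end{itemize}
Consequently $\Delta$ is a summand of an iterated extension of the objects
$\Sigma^jQ\boxtimes P^{(J_j)}$. The integer $\ell$ depends only on $\C_0$, and
$P_0$ generates $\C_0$.
\end{theorem}

\begin{proof}
Write $\C_n=D(R_n)$, and let $P_0$ be as in Proposition~\ref{good}. Since $P_0$ is
silting, $\Ext^2(P_0,P_0\otimes M)=0$ for every $A_0$--module $M$. By
Lemma~\ref{lifting} we can lift $P_0$ step by step, to an object $P\in\C^b$.

Put $\Lambda_n=\REnd(P_n)$. By Lemma~\ref{homs} these form an algebra $\Lambda$ in
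$\B$, acting on $P$.
\medskip

\noindent{\bf Proof of (1).} The functors $-\boxtimes_{\Lambda_n}P_n$ form a
morphism of families, from right $\Lambda_n$--modules in $\C_n^\vee$ to
$\C_n^\vee\otimes\C_n$. Their right adjoints take $\Delta_n$ to the bimodules
$$
Q_n=\RHom_{R_n}(P_n,R_n).
$$
There are base change maps $Q_{n+1}\otimes A_n\to Q_n$, compatible with the
counits of adjunction. To test whether one of them is an isomorphism we may take
$R_n=R_{n+1}\otimes A_n$ and pass to underlying complexes. Lemma~\ref{homs} then
says that it is. That lemma and Lemma~\ref{detecting} also show that $Q_n$ is a
bounded object of $\C_n^\vee$. We obtain a right $\Lambda$--module $Q$ in
$(\C^\vee)^b$, and a map $\varepsilon:Q\boxtimes_\Lambda P\to\Delta$.

The evaluation map
$$
\RHom(P_0,x)\otimes_{\Lambda_0}P_0\la x
$$
is an isomorphism for $x=P_0$, hence for all $x\in\thick(P_0)$. Taking $x=R_0$, we
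see that $\varepsilon_0$ is an isomorphism. By Lemma~\ref{nakayama}(1) so is
$\varepsilon$.
\medskip

\noindent{\bf Proof of (2).} Let $\M_n$ be the category of left
$\Lambda_n$--modules in $\C_n$. This is a formal family. Its limit $\M$ is the
category of left $\Lambda$--modules in $\C$, and
$\M_0=D(\Lambda_0^{op}\otimes R_0)$. We will apply Lemma~\ref{resolving} to
$$
F=\Lambda\otimes P,\qquad y=P.
$$

First we check that $F_0$ is silting. The algebra $\Lambda_0$ is connective, because
$P_0$ has no positive self--extensions. So $F_0$ is connective. For $w\in\M_0$ we have
$$
\RHom_{\M_0}(F_0,w)=\RHom_{\C_0}(P_0,w),
$$
and every map $P_0\to w$ in $\C_0$ factors through the corresponding map $F_0\to w$.
Thus the other two conditions are inherited from $P_0$.

Next we show that $P_0\in\thick(F_0)$ in $\M_0$. Since $R_0$ is smooth, the bimodule
$P_0=P_0\otimes_{R_0}R_0$ lies in the thick subcategory generated by
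$$
\RHom_{R_0}(R_0,P_0)\otimes_{A_0}R_0.
$$
Here $\Lambda_0$ acts on the first factor and $R_0$ on the second. Now use
$R_0\in\thick(P_0)$ in each factor. The first lies in $\thick(\Lambda_0)$ as a left
$\Lambda_0$--module, and the second lies in $\thick(P_0)$. So the product lies in
$\thick(\Lambda_0\otimes P_0)$, as claimed.

It follows that there is an $\ell\ge0$ with $\Ext^i_{\M_0}(P_0,w)=0$ for all $i>\ell$
and all connective $w$. Its definition involves only $\C_0$ and $P_0$.
Lemma~\ref{resolving} now gives (2).
\medskip

The assertion about $\Delta$ is obtained by applying the exact functor
$Q\boxtimes_\Lambda-$ to (2).
\end{proof}

\begin{corollary}
\label{nilpotence}
If a homogeneous class $\alpha\in\HH^*(\C)$ acts as zero on the object $P$, then
$\alpha^{\ell+1}=0$.
\end{corollary}

\begin{proof}
The class $\alpha$ acts naturally on $\C^\vee\hot\C$, through the second factor.
It vanishes on each $Q\boxtimes P^{(J_j)}$. Therefore $\alpha^{\ell+1}$ vanishes on an
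extension of $\ell+1$ shifts of such objects, and on its summand $\Delta$. But the
action of a class on $\Delta$ is the class itself.
\end{proof}

\section{The existence theorem}
\label{S4}

By a {\em $\B$--linear category} we mean a module over $\B$ among small, idempotent
complete stable categories. These form a closed symmetric monoidal category. Since
$\Ind$ is symmetric monoidal and preserves colimits,
$$
\Ind(\X\otimes_\B\X')=\Ind(\X)\otimes_{\Ind(\B)}\Ind(\X'),
$$
and $\X\otimes_\B\X'$ is the subcategory of compact objects.

Let $\C_\bullet$ be admissible. By Remark~\ref{duals} we have linear functors
$$
e:\C^b\otimes_\B(\C^\vee)^b\la\B,\qquad
r:(\C^\vee)^b\otimes_\B\C^b\la\C^\vee\hot\C,
$$
given by the evaluation and the external product.

\begin{lemma}
\label{coevaluation}
There is an object $c\in(\C^\vee)^b\otimes_\B\C^b$ with $r(c)\simeq\Delta$. For any
such $c$, the pair $(e,c)$ makes $(\C^\vee)^b$ dual to $\C^b$.
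\end{lemma}

\begin{proof}
Take $\Lambda$, $P$ and $Q$ as in Theorem~\ref{diagonal}. The bar construction defines
an exact functor $Q\boxtimes_\Lambda-$, from left $\Lambda$--modules in $\C^b$ to
$\Ind((\C^\vee)^b\otimes_\B\C^b)$. Let $c$ be its value on $P$. The functor takes the
free module $\Lambda\otimes P^{(J)}$ to $Q\boxtimes P^{(J)}$, which is compact in this
$\Ind$--category. By Theorem~\ref{diagonal}(2), $c$ is compact too, and so belongs to
$(\C^\vee)^b\otimes_\B\C^b$. The colimit preserving extension of $r$ respects bar
constructions. Hence $r(c)\simeq\Delta$, by Theorem~\ref{diagonal}(1).

Now let $c$ be any object with $r(c)\simeq\Delta$. Consider
$$
\C^b\xrightarrow{1\otimes c}\C^b\otimes_\B(\C^\vee)^b\otimes_\B\C^b
\xrightarrow{e\otimes1}\C^b.
$$
Since the limit functor is lax monoidal, the composite of this functor with the
inclusion $\C^b\subset\C$ is the restriction to $\C^b$ of
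$$
\C\xrightarrow{-\boxtimes\Delta}\C\hot\C^\vee\hot\C
\xrightarrow{\langle-,-\rangle\otimes1}\C.
$$
The latter is the identity, because $\C_\bullet^\vee$ is dual to $\C_\bullet$. These
identifications are $\B$--linear, and the inclusion is fully faithful. So the first
composite is linearly isomorphic to the identity. The other triangle identity is proved
in the same way, using $(\C^\vee)^b\subset\C^\vee$.
\end{proof}

We recall a standard fact about duality.

\begin{lemma}
\label{dual pairs}
Let $(X,X',e_X,c_X)$ and $(Y,Y',e_Y,c_Y)$ be dual pairs in a symmetric monoidal
category. Suppose $f:X\to Y$ and $f':X'\to Y'$ satisfy $e_Y(f\otimes f')=e_X$ and
$(f'\otimes f)c_X=c_Y$. Then $f$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $g=(e_Y\otimes1)(1\otimes f'\otimes1)(1\otimes c_X):Y\to X$. Then
$gf=(e_X\otimes1)(1\otimes c_X)=1$ and $fg=(e_Y\otimes1)(1\otimes c_Y)=1$.
\end{proof}

The last ingredient is Grothendieck duality in the form given to it in~\cite{N}.

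\begin{prop}
\label{adjoints}
Let $F_\bullet:\C_\bullet\to\D_\bullet$ be a morphism of admissible families, and
suppose $F_0$ preserves compact objects. Then $F$ restricts to a functor
$\C^b\to\D^b$, which has a $\B$--linear right adjoint.
\end{prop}

\begin{proof}
By Lemma~\ref{nakayama}(1) each $F_n$ preserves compact objects. As it also preserves
coproducts, it preserves bounded objects. By \cite[Theorems 4.1 and 5.1]{N}, a functor
from a compactly generated category which preserves coproducts and compact objects has a
right adjoint which preserves coproducts. Call this adjoint $F_n^!$.

The natural map $V\otimes F_n^!y\to F_n^!(V\otimes y)$ is an isomorphism for $V=A_n$,
and therefore for all $V\in D(A_n)$. So $F_n^!$ is linear. The case $V=A_{n-1}$ shows
that the $F_n^!$ commute with reduction. Their limit is a $\T$--linear right adjoint of
$F$. If $G$ is a compact generator of $\C_n$ and $y$ is bounded, then
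$\RHom(G,F_n^!y)=\RHom(F_nG,y)$ is bounded. By Lemma~\ref{detecting}, the adjoint
preserves bounded objects.
\end{proof}

\begin{theorem}
\label{existence}
Let $\C_\bullet$ and $\D_\bullet$ be admissible families.
\begin{itemize}
\item[(1)] The $\B$--linear category $\C^b$ is dualizable, with dual $(\C^\vee)^b$.
\item[(2)] The natural functors
$$
\C^b\otimes_\B\D^b\la(\C\hot\D)^b,\qquad
(\C^\vee\hot\D)^b\la\operatorname{Fun}_\B(\C^b,\D^b)
$$
are equivalences.
\item[(3)] Let $(A',I')$ be another pair satisfying our hypotheses, and let $A\to A'$
take $I$ into $I'$. Write $\B'$ for its category of Banach complexes, and $\C'_\bullet$
for the family obtained by base change. Then $\C^b\otimes_\B\B'\simeq(\C')^b$. Moreover,
compatibly in $n$,
$$
\C^b\otimes_\B\B_n\simeq\C_n^b,\qquad
\Ind(\C^b)\otimes_{\Ind(\B)}D(A_n)\simeq\C_n.
$$
\item[(4)] Let $\X$ be a dualizable $\B$--linear category. Any compatible system of
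linear equivalences $\X\otimes_\B\B_n\simeq\C_n^b$ comes from a unique equivalence
$\X\simeq\C^b$.
\item[(5)] If $\C_\bullet$ is smooth and proper, then $\C^b$ is smooth and proper
over $\B$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (1) is Lemma~\ref{coevaluation}.

For (2), consider the external product $\C^b\otimes_\B\D^b\to(\C\hot\D)^b$, and the same
functor for the dual families. They are compatible with the evaluations. They take the
coevaluation of $\C^b\otimes_\B\D^b$ to an object whose image under $r$ is
$\Delta_\C\boxtimes\Delta_\D$, the diagonal of $\C_\bullet\otimes\D_\bullet$. By
Lemma~\ref{coevaluation} this object is a coevaluation for $(\C\hot\D)^b$. So
Lemma~\ref{dual pairs}, in the homotopy category of $\B$--linear categories, gives the
first equivalence. The second follows from it, since by (1) the functor category is
$(\C^\vee)^b\otimes_\B\D^b$.

For (3), base change takes $\Delta_\C$ to $\Delta_{\C'}$. The same argument therefore
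applies to the functor $\C^b\otimes_\B\B'\to(\C')^b$. Taking $A'=A_n$ gives
$\C^b\otimes_\B\B_n\simeq\C_n^b$. For the last equivalence, apply
Lemma~\ref{dual pairs} among presentable $A_n$--linear categories. The reduction
functors to $\C_n$ and $\C_n^\vee$ respect the evaluations, and take $c$ to $\Delta_n$.

For (4), the functor $\X\otimes_\B-$ is $\operatorname{Fun}_\B(\X^\vee,-)$, which
preserves limits. Since $\B=\lim\B_n$, we have $\X=\lim(\X\otimes_\B\B_n)$. The limit of
the given equivalences is then an equivalence $\X\simeq\C^b$. It is unique by the
universal property of $\C^b=\lim\C_n^b$.

For (5), the evaluation and coevaluation of $\C_\bullet$ are morphisms of admissible
families. They preserve compact objects, since $R_0$ is proper and smooth. By (2) their
restrictions to bounded objects are the evaluation and coevaluation of $\C^b$. Now apply
Proposition~\ref{adjoints}.
\end{proof}

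Let $\Nuc(A)$ be the category of nuclear solid $A$--modules of Clausen and Scholze. Call
a presentable $\Nuc(A)$--linear category smooth and proper if it is dualizable, and its
evaluation and coevaluation have linear, colimit preserving right adjoints.

\begin{corollary}
\label{nuclear}
For every smooth and proper formal family $\C_\bullet$ there is a smooth and proper
$\Nuc(A)$--linear category $\mathcal N$, with compatible equivalences
$$
\mathcal N\otimes_{\Nuc(A)}D(A_n)\simeq\C_n.
$$
\end{corollary}

\begin{proof}
We quote two facts. A solid complex which is $I$--complete and discrete modulo $I$ is
nuclear \cite[Theorem 1.3]{AM}. The solid tensor product of two bounded above
$I$--complete complexes is $I$--complete; see \cite[Proposition 2.12.10]{Ma} and
\cite[\S2]{AM}.

By the first fact, $V\mapsto\lim V_n$ is a lax symmetric monoidal functor
$\B\to\Nuc(A)$. By the second, its structure maps are maps of complete objects. They are
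isomorphisms modulo $I$, hence isomorphisms. Put
$$
\mathcal N=\Ind(\C^b)\otimes_{\Ind(\B)}\Nuc(A).
$$
Base change preserves dual pairs and linear adjunctions. The corollary follows from
parts (3) and (5) of Theorem~\ref{existence}.
\end{proof}

\section{The generic fibre}
\label{S5}

In this section $A$ is a complete discrete valuation ring, with maximal ideal $I=(\pi)$
and fraction field $K$. For an admissible family put
$$
\C_K=\C^b\otimes_{\Perf(A)}\Perf(K).
$$
Concretely, one inverts $\pi$ in the morphisms of $\C^b$ and then splits idempotents.
Every Banach space over $K$ is obtained, up to isomorphism, by inverting $\pi$ in a
completed free $A$--module \cite[\S1]{Se}. So by Example~\ref{banach}, $\B_K$ is the
category of bounded complexes of Banach spaces. Clearly $\C_K=\C^b\otimes_\B\B_K$. We
write $\HH^*(\C_K)$ for the graded endomorphisms of the identity, in the category of
$\B_K$--linear endofunctors.

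\begin{theorem}
\label{generic fibre}
Let $\C_\bullet$ be an admissible family.
\begin{itemize}
\item[(1)] The category $\C_K$ is dualizable over $\B_K$, and
$$
\HH^*(\C_K)=\HH^*(\C)\otimes_AK.
$$
\item[(2)] If $\C_\bullet$ is smooth and proper, then so is $\C_K$, and $\HH^*(\C_K)$ is
finite dimensional.
\item[(3)] Suppose $\C_0\ne0$ and $\HH^{-1}(\C_0)=0$. Then $\C_K\neq0$. More precisely,
no power of $\pi$ annihilates the object $P$ of Theorem~\ref{diagonal}.
\end{itemize}
\end{theorem}

\begin{proof}
Dualizability, smoothness and properness follow from Theorem~\ref{existence} by base
change. The same theorem identifies the category of linear endofunctors of $\C_K$ with
$(\C^\vee\hot\C)_K$, and the identity with $\Delta$. This proves (1).

Represent $\HOM(\Delta,\Delta)\in\B$ by a bounded complex $L$ of Banach modules. Then
$H^*(L)=\HH^*(\C)$ and $H^*(L/\pi)=\HH^*(\C_0)$. In the proper case $L/\pi$ has finite
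dimensional cohomology. Since $L$ is complete, it is then a perfect complex over $A$.
This proves (2).

For (3), the exact sequence
$$
\HH^{-1}(\C_0)\la\HH^0(\C)\stackrel{\pi}{\la}\HH^0(\C)
$$
shows that $\HH^0(\C)$ has no torsion. It is a non--zero ring, because $\C_0\neq0$. So
$\pi$ is not nilpotent in it. By Corollary~\ref{nilpotence}, no power of $\pi$ vanishes
on $P$.
\end{proof}

\begin{example}
Let $X$ be a smooth projective variety over a field $k$. Its Hochschild cohomology
consists of self--extensions of the structure sheaf of the diagonal, and vanishes in
negative degrees. Take any $k[[t]]$--point of the formal moduli problem of the Hochschild
complex, as in Example~\ref{examples}. It may combine commutative, Poisson and gerby
directions. By Theorem~\ref{generic fibre} it defines a non--zero, smooth and proper
category over complexes of $k((t))$--Banach spaces.
\end{example}

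\section{Algebraization, and a counterexample}
\label{S6}

We return to a general pair $(A,I)$. A smooth and proper family is {\em algebraizable} if
it is equivalent to the family $D(R\otimes_AA_n)$, for a smooth and proper dg algebra $R$
over $A$. An object $G\in\C$ is {\em perfect} if $G_0$ is compact. We say that $G$ {\em
generates} $\C^b$, or $\C_K$, if no proper thick subcategory contains all the objects
$V\otimes G$ with $V\in\B$.

\begin{theorem}
\label{algebraization}
Let $\C_\bullet$ be a smooth and proper family. The following are equivalent.
\begin{itemize}
\item[(1)] The family is algebraizable.
\item[(2)] The category $\C^b$ is generated by a perfect object.
\end{itemize}
If $A=k[[t]]$ and $I=(t)$, they are also equivalent to
\begin{itemize}
\item[(3)] The generic fibre $\C_K$ is generated by a perfect object.
\end{itemize}
\end{theorem}

\begin{proof}
We begin with an observation. Suppose $G$ is perfect, and $G_0$ is a generator of $\C_0$.
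By Lemma~\ref{nakayama}(1) each $G_n$ is a compact generator of $\C_n$. The algebras
$\REnd(G_n)$ are proper and compatible. Since $\Perf(A)=\lim\Perf(A_n)$
\cite[Lemma 4.2]{Bh}, they are the reductions of a proper $A$--algebra $R$. Thus
$\C_n=D(R\otimes A_n)$ as families, and only the smoothness of $R$ is in question. We
write $G^\vee\in(\C^\vee)^b$ for the free left module. Then $G^\vee\boxtimes G$ is the
system of reductions of $R^e$.

$(1)\Rightarrow(2)$. Let $G$ be the free module over a smooth and proper algebra defining
the family. Then $\Delta\in\thick(G^\vee\boxtimes G)$. Hence every $x\in\C^b$ lies in
$\thick(\langle x,G^\vee\rangle\otimes G)$.

$(2)\Rightarrow(1)$. Let $P$ and $Q$ be as in Theorem~\ref{diagonal}. By hypothesis
$P\in\thick(V\otimes G)$ for some $V\in\B$. As $P_0$ generates $\C_0$, so does $G_0$, and
the observation applies. The object $Q$ is obtained from $P$ by taking the dual over $R$,
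termwise. Since $R$ is proper, the dual of $V\otimes G$ is $\HOM(V,A)\otimes G^\vee$. So
$Q$ lies in the thick subcategory generated by the latter. By Theorem~\ref{diagonal} and
Example~\ref{banach},
$$
\Delta\in\thick\bigl(A^{(J)}\otimes(G^\vee\boxtimes G)\bigr)
$$
for some $J$. Taking inverse limits, we find $R\in\thick(W\otimes_AR^e)$ in $D(R^e)$, where
$W$ is a completed free module.

The module $W$ is flat. The ring $A$ has finite Krull dimension, since $I$ is finitely
generated and lies in the Jacobson radical. So $W$ has finite projective dimension
\cite[II, 3.2.7]{RG}, and $R$ lies in the thick subcategory generated by a free
$R^e$--module. It follows that, for some $N$, any composite
$$
R=M^0\la M^1\la\cdots\la M^N
$$
of maps vanishing on cohomology is zero. Now $A$ is noetherian and $R^e$ is proper. We can
therefore construct such a sequence in which each $H^*(M^j)$ is finitely generated over $A$,
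and the fibre of each map is a finite sum of shifts of $R^e$. Then $R$ is a summand of the
fibre of the composite. Hence $R$ is smooth.

Finally let $A=k[[t]]$. Clearly (2) implies (3). Suppose the perfect object $G$ generates
$\C_K$. By Example~\ref{examples} we may add a perfect summand, and assume that $G_0$
generates $\C_0$. Let $R$ be the resulting proper algebra. The algebra $R/t$ is smooth over
$k$. Thus $R/t$ is perfect over $R^e/t$, and hence over $R^e$. In other words the cone of $t$
on $\Delta$ lies in $\thick(G^\vee\boxtimes G)$.

Let $\mathcal G\subset\C^b$ be the thick subcategory generated by the objects $V\otimes G$.
By what we just proved, it contains the cone of $t$ on every bounded object. So the functor
from $\C^b$ to the idempotent completion of $\C^b/\mathcal G$ inverts $t$, and factors
through $\C_K$. It kills the generators of $\C_K$, and is therefore zero. Thus
$\mathcal G=\C^b$.
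\end{proof}

The statement of Theorem~\ref{diagonal} hardly mentions degrees, and one might expect it to
follow from duality alone. The last example shows that it does not. It is an algebraic
version of a phenomenon which Baker and Lazarev found for Morava $K$--theory~\cite{BL}.

\begin{example}
\label{counterexample}
Let $A=k[[t]]$, where $k$ is a field of characteristic different from $2$. Consider the dg
algebra
$$
R=A[x,x^{-1}],\qquad \deg x=-1,\qquad dx=t.
$$
The element $u=x^2$ is a central cycle. So $R$ is an algebra over the $2$--periodic ring
$S=A[u,u^{-1}]$, and it is a semifree $S$--module with basis $1,x$. In this basis, left
multiplication by $x$ and signed right multiplication by $x$ have the matrices
$$
\begin{pmatrix}0&u\\1&0\end{pmatrix},\qquad
\begin{pmatrix}0&-u\\1&0\end{pmatrix}.
$$
Together with their product and the identity, they form a basis of the matrix algebra. Hence
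$R^{op}\otimes_SR$ acts on $R$ as its full algebra of $S$--linear endomorphisms. The same
holds for the reductions $R_n$ over $S_n$. It follows that $\C_n=D(R_n)$ is smooth and proper
over $S_n$, with Hochschild cohomology $S_n$. The diagonal $\Delta$ of this $2$--periodic
family has graded endomorphism ring $S$, in which $t$ is not nilpotent.

On the other hand, the kernel of the multiplication $R\otimes_AR\to R$ is the free bimodule
on the cycle $x\otimes1-1\otimes x$. Since $t$ is a boundary, it acts as zero on free
bimodules in the derived category. So $t^2$ acts as zero on the diagonal of $R$ over $A$,
and therefore on every object of $\C$.

Consequently $t$ is nilpotent on every object of the thick subcategory generated by external
products, and $\Delta$ does not belong to it. The generic fibre of this family is zero,
although its Hochschild cohomology over $S$ is free of rank one.
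\end{example}

\end{document}
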